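\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,url,amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frP}{\mathfrak{P}}
\newcommand{\frQ}{\mathfrak{Q}}
\newcommand{\cris}{{\mathrm{cris}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
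\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A Bertini theorem for special subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A very general complete intersection in a Shimura variety meets each of the countably many special subvarieties in at most the expected dimension. We prove that such complete intersections exist over number fields. For a Shimura variety of abelian type over a large enough number field, 100\% of the complete intersections of a given large degree have no atypical intersection at all. This holds in every dimension in which a complete intersection can avoid the boundary. For example, for each $g\geq 3$ there is a projective subvariety of $\calA_g$ of dimension $g-2$, defined over $\Qbar$, all of whose complex points are Hodge generic and all of whose algebraic points have open Galois image. The dimension $g-2$ is optimal. The proofs come from a $p$-adic criterion, which rests on a bound for the ramification of unlikely points that is valid in every dimension.
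\end{abstract}
\maketitle

\section{Introduction}
Many properties of algebraic varieties hold outside a countable union of proper subvarieties of a parameter space. Since $\Qbar$ is countable, such a union might contain every algebraic point, and it takes arithmetic to show that it does not. The basic example is a consequence of Serre's form of the Hilbert irreducibility theorem \cite[\S10.6]{SerreMW}; see also Noot \cite{Noot}:
\begin{quote}
\it
Every Shimura variety has a $\Qbar$-point that lies on no proper special subvariety.
\end{quote}
Maulik and Poonen \cite{MP} found a $p$-adic approach to statements of this kind. They showed that the locus where the Picard number jumps in a family is $p$-adically nowhere dense.

For a subvariety $V$ of positive dimension, the intersections with special subvarieties are the subject of the Zilber--Pink conjecture. It predicts that $V$ has only finitely many maximal atypical intersections; see Habegger and Pila \cite{HP} and the survey \cite{Daw}. Many cases are known when $V$ is not defined over $\Qbar$ \cite{BD,KT,AEF,GenericZP}. A proof for abelian varieties was announced in \cite{OpenAIab}. There is also a very recent preprint on mixed Shimura varieties \cite{OpenAImixed}, which we have not been able to consult. We use none of these results.

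The conjecture is a finiteness statement, and it does not say that the finite set is ever empty. If $V$ is required to be projective, then the atypical intersections cannot be removed by shrinking $V$. So we ask whether Serre's theorem remains true when the point is replaced by a projective variety.

\begin{definition}
Let $S$ be a connected Shimura variety. A subvariety $V\subseteq S$ of pure codimension $c$ is \emph{typical} if for every special subvariety $Z\subseteq S$ the following hold.
\begin{enumerate}
\item If $\dim Z<c$, then $V\cap Z=\emptyset$.
\item If $\dim Z\geq c$, then $\dim (V\cap Z)\leq \dim Z-c$.
\end{enumerate}
\end{definition}

Over $\C$, a very general complete intersection is typical. We prove that this persists over number fields.

Let $S$ be a connected Shimura variety of abelian type, of neat level and of dimension $n$. Descend $S_{\Qbar}$ to a number field $F$ and fix a locally closed embedding $S\subseteq\PP^r_F$, with closure $\overline S$ and boundary $\partial S=\overline S\smallsetminus S$. Fix an integer $c$ with
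\begin{equation}\label{eq:c}
1\leq c\leq n,\qquad c>\dim\partial S.
\end{equation}
Let $T$ be the affine space of $c$-tuples $t=(h_1,\dots,h_c)$ of forms of degree $d$ on $\PP^r$, and put
\[
V_t=S\cap\{h_1=\dots=h_c=0\}.
\]
We order $T(\calO_F)$ by the largest archimedean absolute value of a coefficient.

\begin{theorem}\label{thm:main}
There are integers $d_0$ and $f_0$, depending only on the Shimura datum, with the following property. Suppose that $d\geq d_0$ and that $F$ has infinitely many primes of residue degree at least $f_0$. Then, for a set of $t\in T(\calO_F)$ of density one, $V_t$ is smooth, projective and typical.
\end{theorem}

The condition on $F$ holds as soon as $F$ contains $\Q(\zeta_\ell)$ for a prime $\ell>f_0$. In particular, typical complete intersections over $\Qbar$ exist for every $c$ as in \eqref{eq:c} and every $d\geq d_0$. The second inequality in \eqref{eq:c} is what makes $V_t$ projective. It is no restriction if $S$ is compact, or if $S$ is a Hilbert modular variety in its Baily--Borel embedding.

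The method also controls Galois representations, without assuming the Mumford--Tate conjecture. Let $\calA_{g,N}$ be the moduli space over $\Q(\zeta_N)$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N\geq3$ structure.

\begin{theorem}\label{thm:Ag}
Let $g\geq3$, and let $S=\calA_{g,N}$ be embedded through its Satake compactification. Let $F\supseteq\Q(\zeta_N)$ have infinitely many primes of residue degree at least $4g^2$; this is automatic if $N$ is a prime larger than $4g^2$. Suppose that $1\leq n-c\leq g-2$ and $d\geq d_0(g)$. Then, for a set of $t\in T(\calO_F)$ of density one, $V_t$ is a smooth projective geometrically irreducible variety of dimension $n-c$ such that:
\begin{enumerate}
\item for every $x\in V_t(\C)$, the abelian variety $A_x$ has Mumford--Tate group $\GSp_{2g}$, and so is simple with endomorphism ring $\Z$;
\item for every $x\in V_t(\Qbar)$ and every prime $\ell$, the $\ell$-adic Galois representation of $A_x$ has open image in $\GSp_{2g}(\Q_\ell)$.
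\end{enumerate}
\end{theorem}

\begin{remark}
The bound $g-2$ cannot be improved, even over $\C$. A Hodge generic subvariety of $\calA_g$ of dimension $g-1$ contains a dense set of non-simple abelian varieties, by Khelifa and Urbanik \cite{KU}; see also \cite{GMST}.
\end{remark}

Our proof does not treat points of bad reduction, and it needs primes of large residue degree. The following therefore remains open.

\begin{question}
Is $V_t$ typical for almost all $t$ when $c\leq\dim\partial S$, or when $F$ is an arbitrary field of definition of $S$?
\end{question}

Both theorems follow from one $p$-adic statement. The idea is that the periods of all local Galois conjugates of an unlikely point lie on a single variety of bounded degree, and that these conjugates impose more conditions than a general $V_t$ can satisfy.

Since $S$ is of abelian type, $S_{\Qbar}$ has a finite \'etale cover $S'$ carrying a polarized abelian scheme that comes from a Shimura datum of Hodge type. Let $g$ be its relative dimension. We write $V_t'$ for the preimage of $V_t$ in $S'$, and $A_x$ for the fibre at $x\in S'$. For a prime $p$, put $W=W(\overline{\F}_p)$ and $K_0=W[1/p]\subset\C_p$.

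\begin{definition}\label{def:constrained}
Let $A$ be an abelian variety of dimension $g$ with good reduction over a finite extension of $K_0$. Let $\DD=H^1_{\cris}(A_{\overline{\F}_p}/W)[1/p]$, so that the Hodge filtration is a $g$-plane $\Fil\subset\DD\otimes\overline K_0$. We say that $A$ is \emph{$j$-constrained} if there is a connected reductive $K_0$-subgroup $M\subseteq\GL(\DD)$ satisfying the following conditions.
\begin{enumerate}
\item {\it Frobenius:} $M$ is stable under conjugation by the crystalline Frobenius $\Phi$.
\item {\it Splitting:} $\Fil$ is the weight one space of a cocharacter of $M_{\overline K_0}$ with weights $0$ and $1$.
\item {\it Dimension:} the $M$-orbit of $\Fil$ in the Grassmannian has dimension $j$.
\end{enumerate}
A point $x\in S'(\overline K_0)$ is \emph{constrained} if $A_x$ is $j$-constrained for some $j<c$.
\end{definition}

\begin{theorem}[$p$-adic Bertini theorem]\label{thm:criterion}
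Let $d\geq d_0(g,n)$. There is a nonzero polynomial $\Delta\in\Qbar[T]$ such that the following holds for all large $p$. Fix an embedding $\Qbar\to\C_p$ inducing a prime $\frp$ of $F$ of residue degree at least $4g^2$. Then
\[
\{t\in T(\calO_{F_\frp}) : \Delta(t)\text{ is a unit and }V'_t\text{ has a constrained point}\}
\]
is contained in a closed set of Haar measure zero.
\end{theorem}

The difficulty, compared with the case of points, is that $V_t$ has $p$-adic points of arbitrarily large ramification and residue degree. Treating ramified and unramified points separately goes back to the work of Raynaud \cite{Raynaud}, Coleman \cite{Coleman} and Buium \cite{Buium} on the Manin--Mumford conjecture. Dogra and Pandit \cite{DP} extended it to the Zilber--Pink problem for curves in abelian varieties. Dogra and Saha \cite{DS} treat subvarieties of abelian varieties of any dimension, for points of bounded ramification. The benefit of a large residue degree is an insight of Lawrence and Venkatesh \cite{LV}. Our main new ingredient is the treatment of ramified points in any dimension. It replaces Galois conjugates by conjugates modulo $p$, a device familiar from the work of Deligne \cite{DeligneClose} and Fontaine \cite{Fontaine} on ramification.

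Section~\ref{sec:criterion} contains the proof of Theorem~\ref{thm:criterion}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:special} and Theorem~\ref{thm:Ag} in Section~\ref{sec:galois}.

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

Let $F'\supseteq F$ be a number field over which $S'\to S$ and the abelian scheme are defined. Let $R$ be obtained from $\calO_{F'}$ by inverting a sufficiently divisible integer. Then $R$ is unramified over $\Z$, and our data spread out to a smooth $R$-scheme $\calS$, open in its closure $\overline\calS\subseteq\PP^r_R$, a finite \'etale cover $\calS'\to\calS$, and an abelian scheme over $\calS'$. Let $\calH$ be its first de Rham cohomology, with the Gauss--Manin connection and the Hodge subbundle $\Fil$.

Cover $\calS'$ by finitely many affine open sets, called \emph{charts}. On each chart $\calX$ we choose:
\begin{itemize}
\item \'etale coordinates $s=(s_1,\dots,s_n)$;
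\item a frame of $\calH$ in which $\Fil$ is the constant plane $L_0$ spanned by the first $g$ vectors;
\item a homogeneous coordinate $\omega$ of $\PP^r$ that is invertible on $\calX$.
\end{itemize}
We regard a form $h$ of degree $d$ as the function $h/\omega^d$ on $\calX$, and we write $x'-x$ for $s(x')-s(x)$. Parallel transport from $x$ to $x'$ is given by a series
\begin{equation}\label{eq:transport}
\Pi(x,x')=\sum_{m\in\Z_{\geq0}^n}\Pi_m(x)\frac{(x'-x)^m}{m!},
\end{equation}
where $\Pi_0=1$ and the $\Pi_m$ are matrices over $\calO(\calX)$. Let $\Gr$ be the Grassmannian of $g$-planes in $2g$-space. The \emph{period map} at $x$ is
\[
\per_x(x')=\Pi(x,x')^{-1}L_0\in\Gr.
\]
At a point $x$ of characteristic zero it is a closed immersion of formal neighbourhoods, because the datum is of Hodge type.

\subsection{Varieties of periods}\label{sec:periods}
Let $M\subseteq\GL_{2g}$ be a connected reductive group over an algebraically closed field of characteristic zero. Call a cocharacter of $M$ \emph{balanced} if its weights are $0$ and $1$, each with multiplicity $g$. The weight one spaces of the balanced cocharacters form finitely many $M$-orbits in $\Gr$. These orbits are closed, since the stabilizers are parabolic. Let $\check Z(M,j)$ be the union of those of dimension $j$.

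\begin{lemma}\label{lem:types}
Up to the action of $\GL_{2g}$, there are finitely many varieties $\check Z(M,j)$, and they are defined over $\Q$.
\end{lemma}

\begin{proof}
The balanced cocharacters generate a connected normal subgroup $M^\flat$ of $M$. The group $M$ is generated by $M^\flat$ and its centralizer, and the centralizer fixes all the planes in question. So we may assume that $M=M^\flat$. A maximal torus of $M$ is then generated by the balanced cocharacters that it contains, because their span is stable under the Weyl group.

After conjugation the torus is diagonal, so there are finitely many possibilities for it. The roots are differences of weights of the standard representation, and they determine the coroots through the trace form. The root datum and the weights determine $M$ and its representation up to isomorphism, and both have split models over $\Q$.
\end{proof}

We call these $\GL_{2g}$-orbits \emph{types}. Consider a type whose members have dimension $j$ and Pl\"ucker degree $\delta$. The Chow form of a member in the Grassmannian of a space $H$ spans a line in
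\[
E(H)=\bigl(\operatorname{Sym}^\delta{\textstyle\bigwedge^g}H\bigr)^{\otimes(j+1)}.
\]
Fix an integer $b=b(g)$ that is at least $g\delta(j+1)$ for every type. Write $E=E(\Z^{2g})$, and let
\[
I\subseteq\PP(E)\times\Gr
\]
be the Zariski closure over $\Z$ of the set of pairs consisting of the Chow point of a member and a point of that member. The scheme $I$ is stable under $\GL_{2g}$. In characteristic zero its image in $\PP(E)$ has dimension at most $4g^2-1$. Its fibres there have dimension at most $j$, since each lies in the support of a $j$-dimensional cycle.

Let $\Gamma(z)$ be a polynomial in one variable of degree at most $9b+2$, with coefficients in $E$ over a field of characteristic zero. Let $Y_\Gamma\subseteq\Gr$ be the Zariski closure of
\[
\{L : ([\Gamma(z)],L)\in I\text{ for some $z$ with }\Gamma(z)\neq0\}.
\]
Then $\dim Y_\Gamma\leq j+1$. These sets form a constructible family. Hence there is $D=D(g)$ bounding the degrees of the geometric components of all the $Y_\Gamma$ and all the $\check Z(M,j)$.

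\subsection{General position}

\begin{lemma}\label{lem:position}
If $d\geq d_0(g,n)$, there is a nonzero $\Delta\in R[T]$ with the following properties.
\begin{enumerate}
\item Over the locus where $\Delta$ is invertible, $\overline\calS\cap\{h_1=\dots=h_c=0\}$ is contained in $\calS$ and is smooth of relative dimension $n-c$. Its fibres are geometrically connected if $c<n$.
\item Let $\Omega\supseteq F'$ be an algebraically closed field, let $t\in T(\Omega)$ satisfy $\Delta(t)\neq0$, and let $x\in V_t'(\Omega)$. Let $Y\subseteq\Gr_\Omega$ be irreducible, of dimension at most $c$ and degree at most $D$. Then $V'_t\cap\per_x^{-1}(Y)$ has dimension zero in the formal neighbourhood of $x$, or is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:c} and the usual Bertini theorems.

For (2), fix a chart $\calX$. Let $\calC$ be the product of $\calX_{F'}$ with the Chow variety of cycles in $\Gr$ of dimension at most $c$ and degree at most $D$. Its dimension is bounded in terms of $g$ and $n$, and we assume that $d\geq\dim\calC$. Let $B\subseteq T\times\calC$ be the set of $(t,x,Y)$ for which the intersection has positive dimension. If $J$ is the ideal of the intersection and $\frm$ is the ideal of $x$, this means that $J+\frm^k$ has colength at least $k$ for every $k$. By \eqref{eq:transport} these are Zariski closed conditions. It suffices to show that the closed set $B$ does not dominate $T$.

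Suppose that it does, and take a point $(t,x,Y)$ of $B$ above the generic point of $T$. Let $k_0$ be the field generated over $F'$ by $(x,Y)$, and let $k_l$ be generated over $k_{l-1}$ by the coefficients of $h_l$. Centre the coordinates $s$ at $x$. Choose a non-maximal prime $\frp_c\supseteq J$ of $k_c[[s]]$, and put
\[
\frp_l=\frp_c\cap k_l[[s]],\qquad n_l=\dim k_l[[s]]/\frp_l.
\]
Extending the coefficient field does not change Hilbert functions, and $\per_x$ is a closed immersion. Therefore
\[
c\geq n_0\geq n_1\geq\dots\geq n_c\geq1.
\]
So $n_{l-1}=n_l$ for some $l$, and then $\frp_l$ is a minimal prime over $\frp_{l-1}k_l[[s]]$.

A derivation $\partial$ of $k_l/k_{l-1}$ acts on the coefficients of $k_l[[s]]$ and preserves $\frp_{l-1}k_l[[s]]$. In characteristic zero it also preserves the minimal primes over this ideal \cite{Seidenberg}. Hence $\partial h_l\in\frp_l$. The map $\partial\mapsto\partial h_l$ is injective and $k_l$-linear, so $\trdeg(k_l/k_{l-1})$ is at most the dimension of the space of forms of degree $d$ lying in $\frp_l$.

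This space has codimension at least $d+1$. Indeed, $S'\to\PP^r$ is unramified, so some affine linear function $y$ vanishing at $x$ is not in $\frp_l$, and $1,y,\dots,y^d$ are linearly independent modulo $\frp_l$. We conclude that
\[
\dim T\leq\trdeg(k_c/F')\leq\dim\calC+\dim T-(d+1),
\]
which contradicts $d\geq\dim\calC$.
\end{proof}

We fix $\Delta$ from now on. Given a homomorphism $R\to W$ and $t\in T(W)$ with $\Delta(t)$ a unit, part (1) shows that every $\overline K_0$-point of $V'_t$ is an integral point of some chart.

\subsection{Ramified points}\label{sec:ramified}
Let $\calO$ be the valuation ring of $\C_p$, with $v(p)=1$ and $|p|=1/p$. The valuation of a vector is the least valuation of its entries, and a vector is \emph{primitive} if its valuation is zero. We assume that $p>\max(3b,9)$ and put
\[
\epsilon=\frac{2}{p-1}.
\]
Suppose that $x,x'\in\calX(\calO)$ have the same reduction and $v(x'-x)\geq\epsilon$. The term of index $m$ in \eqref{eq:transport} has valuation at least $|m|/(p-1)$. So $\Pi(x,x')$ converges to an element of $\GL_{2g}(\calO)$, and modulo $p$ only the terms with $|m|<p$ contribute.

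The aim of this subsection is the following result.

\begin{proposition}\label{prop:unramified}
For all large $p$, all homomorphisms $R\to W$, and all $t\in T(W)$ with $\Delta(t)$ a unit, every constrained point of $V_t'$ is congruent modulo $p^\epsilon$ to a $W$-point of $\calS'$.
\end{proposition}

A ramified point has a continuous family of conjugates modulo $p$. We show that, in a horizontal frame, their Chow forms move along a rational curve of bounded degree. For large $p$ this contradicts Lemma~\ref{lem:position}.

\subsubsection{Conjugates modulo $p$}
Let $K/K_0$ be an extension of degree $e$ with uniformizer $\pi$, so that $\calO_K/p=\overline\F_p[\pi]/(\pi^e)$. Let $Q\geq p$ be a power of $p$. Call $u\in\calO$ \emph{admissible} if $v(u/\pi-1)\geq1/Q$. For admissible $u$ there is a homomorphism of $W$-algebras
\[
\iota_u\colon\calO_K\longrightarrow\calO/p,\qquad \pi\longmapsto u,
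\]
and $(u/\pi)^Q\equiv1\bmod p$. For a vector of power series, $|\cdot|_\rho$ denotes the largest Gauss norm of an entry at radius $\rho$.

\begin{lemma}\label{lem:curve}
Let $\Theta\in K_0[[w]]^N$ converge on the open unit disc and satisfy
\begin{equation}\label{eq:growth}
|\Theta|_\rho\leq p^b\,|\Theta|_{\rho^p}\qquad(0<\rho<1).
\end{equation}
Put $y=\pi^Q$, and suppose that $\xi=\pi^{-k}\Theta(y)$ is primitive for some $k\in\Z$. Then there is $\Gamma\in\calO_K[z]^N$ of degree at most $9b+2$ such that, for every admissible $u$, the vector $\iota_u(\xi)$ is a unit multiple of $\Gamma(z)\bmod p$ for some $z\in\calO$.
\end{lemma}

\begin{proof}
Put $\rho=|y|^{1/2}$. Adding an entry of largest norm to each entry of smaller norm, we may assume that $|\Theta_l|_\rho=|\Theta|_\rho$ for all $l$. Then $|\Theta_l|_{\rho^{1/p}}\leq p^b|\Theta_l|_\rho$. If $\Theta_l$ has $n_l$ zeros in $|w|\leq\rho$, it follows that $n_lv(y)(1-1/p)/2\leq b$. Hence
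\[
n_l\,v(y)\leq3b.
\]
By Weierstrass preparation, $\Theta_l=P_lG_l$, where $P_l\in K_0[w]$ has degree $n_l$ and $G_l=1+\sum_{i\geq1}b_iw^i$ with $v(b_i)>-iv(y)/2$. If $iv(y)<2$, then $b_i\in W$. If $iv(y)\geq2$, then $v(b_iy^i)>1$. So $G_l(y)$ is a unit congruent modulo $p$ to an element of $W[y]$, and $\iota_u(G_l(y))=G_l(y)\bmod p$.

For admissible $u$, define a homomorphism $\chi\colon K^\times\to(\calO/p)^\times$ by $\chi(\pi)=u/\pi$ and by $\chi(a)=\iota_u(a)/a$ for units $a$. Then $\iota_u(a)=\chi(a)a$ for all nonzero $a\in\calO_K$. Moreover $\chi$ is trivial on $y$ and on the units of $W[y]$. Put $\alpha=\chi(p)$, so that $\chi(a)=\alpha^{v(a)}$ for $a\in K_0^\times$.

\medskip
Suppose first that $Q\nmid e$. The nonzero terms $ay^i$ of $P_l(y)$ have distinct valuations. Indeed, if $v(ay^i)=v(a'y^{i'})$, then $|v(a)-v(a')|\leq3b<p$ and $Q$ divides $e(v(a)-v(a'))$, which forces $v(a)=v(a')$ and $i=i'$. Thus $\xi_l/G_l(y)$ is a sum of integral terms $\theta=\pi^{-k}ay^i$, and
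\[
\iota_u(\theta)=\chi(\pi)^{-k}\alpha^{v(a)}\theta.
\]
Only the terms with $v(\theta)<1$ matter. For these, and for all $l$, the integers $v(a)$ lie in one interval of length $3b+1$. Removing a common unit, we find that $\iota_u(\xi)$ is the value at $z=\alpha$ of a polynomial of degree at most $3b+1$ that is independent of $u$.

\medskip
Suppose now that $e=Qe'$, so that $v(y)=1/e'$. Let $\Lambda$ be the $W$-span of $1,y,\dots,y^{e'-1}$. Its nonzero elements attain every valuation in $\frac1{e'}\Z_{\geq0}$, with every leading coefficient. Since $\Lambda$ is closed, we can choose $\tau\in y^{e'}+\Lambda$ of maximal valuation. Either $\tau=0$, or $v(\tau)>1$ and $Q\nmid ev(\tau)$. In both cases $\tau=y^{e'}+p\nu$ for a unit $\nu\in\Lambda$.

Put $\beta=\chi(\tau)$, with $\beta=1$ if $\tau=0$, and put $\gamma=\tau/(p\nu)$. Applying $\iota_u$ to the identity $1=\gamma-y^{e'}/(p\nu)$ gives
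\begin{equation}\label{eq:alpha}
\alpha=1+\gamma(\beta-1).
\end{equation}

The element $\tau$ is the value at $y$ of a monic polynomial of degree $e'$. Repeated division by this polynomial writes $P_l(y)$ as a sum of terms $ay^i\tau^j$ with $a\in K_0$, $0\leq i<e'$ and $0\leq j\leq3b$. The nonzero terms have distinct valuations, because $3b<p$ and $Q\nmid ev(\tau)$ when $\tau\ne0$. Thus $\xi_l/G_l(y)$ is a sum of integral terms $\theta=\pi^{-k}ay^i\tau^j$, and
\[
\iota_u(\theta)=\chi(\pi)^{-k}\alpha^{v(a)}\beta^j\theta.
\]
If $v(\tau)\geq2$, then $\alpha=1$ by \eqref{eq:alpha}. If $v(\tau)<2$, then for the terms with $v(\theta)<1$ the integers $v(a)$ lie in one interval of length $6b+2$. In either case we remove a common unit and substitute \eqref{eq:alpha}. This expresses $\iota_u(\xi)$ as the value at $z=\beta$ of a polynomial of degree at most $9b+2$ that is independent of $u$.
\end{proof}

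To apply Lemma~\ref{lem:curve} to a point, we need the point to be close to a function of $\pi^Q$, but far enough from one that $\iota_u$ moves it. This can be arranged by enlarging the field.

\begin{lemma}\label{lem:normal}
Let $x\in\overline K_0^{\,n}$ satisfy $0<v(x)<\epsilon$. There are $K$, $\pi$ and $Q$ as above such that $x\in\calO_K^n$ and the expansion
\[
x\equiv\sum_{0<i<e}a_i\pi^i\bmod p,\qquad a_i\in\overline\F_p^{\,n},
\]
has the following property. The least index $i_0$ with $a_{i_0}\neq0$ and $Q\nmid i_0$ exists, and $\epsilon\leq i_0/e<3\epsilon$.
\end{lemma}

\begin{proof}
Start with any $K$ containing the entries of $x$, and any $\pi$. Let $q$ be the largest power of $p$ that divides every $i<\epsilon e$ with $a_i\neq0$. If $a_i\neq0$ for some $i<3\epsilon e$ not divisible by $q$, take $Q=q$.

Otherwise $x\equiv\varphi(\pi^q)$ modulo terms of valuation at least $3\epsilon$, where $\varphi\in\overline\F_p[w]^n$. The least exponent $j$ in $\varphi$ that is prime to $p$ satisfies $jq<\epsilon e$. Since $\epsilon pe/q>p$, there is an integer $m>p$, prime to $p$, with
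\[
\epsilon\leq \frac{mq}{pe}<2\epsilon.
\]
Let $\pi_1$ be a root of $w^p+w^m=\pi$ of positive valuation. It is a uniformizer of an extension $K_1/K$ of degree $p$. Modulo $p$ we have $\varphi(\pi^q)=\varphi_1(\pi_1^q)$, where $\varphi_1(w)=\varphi(w^p+w^m)$. As
\[
\varphi_1'(w)=mw^{m-1}\varphi'(w^p+w^m),
\]
the least exponent in $\varphi_1$ that is prime to $p$ is $m+p(j-1)$. The corresponding term has valuation $mq/(pe)+(j-1)q/e$, which lies in $[\epsilon,3\epsilon)$. So $K_1$, $\pi_1$ and $Q=pq$ have the required property.
\end{proof}

\subsubsection{Moving a constrained point}

\begin{lemma}\label{lem:move}
Let $x$ be an integral constrained point of a chart $\calX$ that is not congruent modulo $p^\epsilon$ to a $W$-point. There are a type with $j<c$, and $\Gamma\in (E\otimes\calO)[z]$ of degree at most $9b+2$, with the following property. For every rational $\eta\in[4\epsilon,1)$ there are $z\in\calO$ and $x'\in\calX(\calO)$, with the same reduction as $x$, such that:
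\begin{enumerate}
\item $v(x'-x)=\eta$;
\item if $h\in\calO(\calX_W)$ and $h(x)=0$, then $h(x')\equiv0\bmod p$;
\item $\Gamma(z)$ is primitive and $([\Gamma(z)],\per_x(x'))\in I(\calO/p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Centre the coordinates at a $W$-point with the same reduction as $x$, and identify points of the residue disc with their coordinates. Then $0<v(x)<\epsilon$. Take $K$, $\pi$, $Q$ and the $a_i$ from Lemma~\ref{lem:normal}. Using Teichm\"uller lifts, put
\[
\psi(w)=\sum_i[a_i]w^i,\qquad\psi_0(w)=\sum_{Q\mid i}[a_i]w^{i/Q},\qquad x_0=\psi_0(\pi^Q).
\]
Then $v(x-x_0)\geq\epsilon$, and $\iota_u(x_0)=x_0\bmod p$ for every admissible $u$.

The space $\DD$ of Definition~\ref{def:constrained} is the fibre of $\calH[1/p]$ at the centre. Its elements extend to horizontal sections on the whole open residue disc, and evaluation at $x$ is the comparison of crystalline with de Rham cohomology \cite{BO}. Let $M$ and $j$ be as in the definition. The variety $\check Z=\check Z(M,j)$ is canonically attached to $M$, so it is defined over $K_0$ and stable under $\Phi$. Its Chow form $\lambda\in E(\DD)$ therefore satisfies $\Phi\lambda=a\lambda$ for some $a\in K_0^\times$. Since $p\Phi^{-1}$ is integral on $H^1_\cris$, the operator $p^b\Phi^{-1}$ is integral on $E(H^1_\cris)$. Hence $v(a)\leq b$.

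Pull the abelian scheme back to $W[[w]]$ along $\psi_0$, and let $\Theta(w)$ be the horizontal section with $\Theta(0)=\lambda$. Let $\Phi(w)$ be the matrix of Frobenius on $E(\calH)$ for the lift $w\mapsto w^p$, and let $\sigma$ be the Frobenius of $W$. Then
\[
a\,\Theta(w)=\Phi(w)\,\Theta^\sigma(w^p),
\]
because both sides are horizontal and they agree at $w=0$. The entries of $\Phi(w)$ lie in $W[[w]]$, so \eqref{eq:growth} holds. Lemma~\ref{lem:curve} gives a primitive multiple $\xi_0$ of $\Theta(\pi^Q)$ and a polynomial $\Gamma_0$. We put $\Gamma=\Pi(x_0,x)\Gamma_0$.

Let $u$ be admissible, and let $x'=x+\psi(u)-\psi(\pi)$. Then $x'\bmod p$ is the point $\iota_u(x)$, which gives (2). The vector $\Pi(x_0,x)\xi_0$ is a primitive Chow form of $\check Z$ in the fibre at $x$, and $\check Z$ contains the Hodge filtration of $A_x$. Thus
\[
([\Pi(x_0,x)\xi_0],L_0)\in I(\calO_K).
\]
We apply $\iota_u$ to this relation. Modulo $p$, the matrix $\Pi(x_0,x)$ is a power series over $W$ in $x_0$ and $x$, so $\iota_u$ carries it to $\Pi(x_0,x')=\Pi(x,x')\Pi(x_0,x)$. Also $\iota_u(\xi_0)$ is a unit multiple of some $\Gamma_0(z)$. Therefore
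\[
([\Pi(x,x')\Gamma(z)],L_0)\in I(\calO/p),
\]
and (3) follows because $I$ is stable under $\GL_{2g}$.

It remains to choose $u=\pi(1+\delta)$ so that (1) holds. We have
\[
x'-x=\sum_{m\geq1}\delta^m\sum_{0<i<e}[a_i]\binom im\pi^i.
\]
Let $m$ be the largest power of $p$ dividing $i_0$. Then $m\leq Q/p$, and $\binom{i_0}{m}$ is a unit. The nonzero terms of the inner sum have distinct valuations, so for this $m$ it has valuation at most $i_0/e<3\epsilon$. On the disc $v(\delta)\geq1/Q$, the minimum of $v(x'-x)$ is therefore less than $3\epsilon+1/p\leq4\epsilon$. On the disc $v(\delta)\geq\varrho$, this minimum is a continuous piecewise linear function of $\varrho$, with rational coefficients, that tends to infinity. So it takes the value $\eta$ at a rational $\varrho\geq1/Q$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:unramified}}
Suppose that there is a counterexample $(t,x)$ for each $p$ in an infinite set of primes, and let $\Gamma$ be given by Lemma~\ref{lem:move}. We may assume that the chart $\calX$ and the type do not depend on $p$. Let $P$ be the coordinate ring of the affine $R$-scheme of triples $(t,x,\Gamma)$ with $\Delta(t)$ invertible, $x\in\calX$ and $\deg\Gamma\leq9b+2$. It has finite Krull dimension. Let $\calO^*$ be a nonprincipal ultraproduct of the rings $\calO$ over our set of primes. It is a valuation ring, and the counterexamples define a homomorphism $P\to\calO^*$.

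Since $\epsilon\to0$ as $p\to\infty$, we can choose rationals $\eta_i=\eta_i(p)\in[4\epsilon,1)$, for $0\leq i\leq\dim P$, such that $\eta_0\to0$ and $\eta_{i+1}/\eta_i\to0$. Define prime ideals of $\calO^*$ by
\begin{align*}
\frQ_i&=\{a : v(a)\geq m\eta_i\text{ for every positive integer }m\},\\
\frP_i&=\{a : v(a)\geq \eta_i/m\text{ for some positive integer }m\}.
\end{align*}
Then $p\in\frQ_0\subset\frP_0\subset\frQ_1\subset\frP_1\subset\cdots$. By the definition of Krull dimension, there is an $i$ for which $\frQ_i$ and $\frP_i$ have the same preimage in $P$. Let $\kappa$ be the residue field of $P$ at this preimage. It contains $F'$, since a nonzero element of $R$ is a unit at almost all primes. We now regard $(t,x,\Gamma)$ as a $\kappa$-point.

The ring $\calO^*_{\frP_i}/\frQ_i$ is a valuation ring with the real valuation $\lim v/\eta_i$. It contains the field $\kappa$, and $p$ is zero in it. Let $\calO'$ be its completion. Apply Lemma~\ref{lem:move} with $\eta=\eta_i$ for each $p$. This gives $z\in\calO'$ and a vector $x'-x\in(\calO')^n$ of valuation one. Substituting this vector for $s-s(x)$ defines a homomorphism
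\[
\operatorname{ev}\colon\kappa[[s-s(x)]]\longrightarrow\calO'.
\]

Fix $k$. For large $p$, the values $h_l(x')$ and $\Pi(x,x')$ agree with their Taylor polynomials at $x$ of degree less than $k$, up to an error of valuation at least $k\eta_i$. The coefficients of these polynomials come from $P[1/k!]$. So the images of $h_l(x')$ and $\Pi(x,x')$ in $\calO'$ are obtained by applying $\operatorname{ev}$ to their Taylor series.

By Lemma~\ref{lem:move}(2), the kernel of $\operatorname{ev}$ contains $h_1,\dots,h_c$. By Lemma~\ref{lem:move}(3), we have $([\Gamma(z)],\per_x(x'))\in I(\calO')$, so the kernel also contains the ideal of $\per_x^{-1}(Y_\Gamma)$. Now $Y_\Gamma$ is defined over $\kappa$ and has dimension at most $j+1\leq c$, and $\Delta(t)\neq0$ in $\kappa$. Lemma~\ref{lem:position}(2), applied to the geometric components of $Y_\Gamma$, shows that the kernel contains a power of the maximal ideal. This is impossible, because $\calO'$ is a domain and $x'-x\neq0$. \qed

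\subsection{Frobenius conjugates}
Fix a large prime $p$, a homomorphism $R\to W$, and a chart $\calX$. Extend $\sigma$ to an automorphism of $\overline K_0$. Let $\calX_i$ be the base change of $\calX_W$ by $\sigma^i$, with its bundle $\calH_i$, and let $X_i$ be the affinoid generic fibre over $\C_p$ of its $p$-adic completion. An integral point $x$ of $\calX$ has conjugates $\sigma^ix\in X_i$.

\begin{lemma}\label{lem:affinoid}
For every $f\geq1$ there is an affinoid space $\calZ\subseteq X_0\times\dots\times X_{f-1}$ with
\[
\dim\calZ\leq4g^2-1+f(c-1)
\]
that contains $(x,\sigma x,\dots,\sigma^{f-1}x)$ whenever $x$ is a constrained point congruent modulo $p^\epsilon$ to a $W$-point of $\calX$.
\end{lemma}

\begin{proof}
Let $\phi\colon X_i\to X_{i+1}$ be the lift of the relative Frobenius that raises the coordinates $s$ to the $p$-th power. The crystalline Frobenius is a horizontal isomorphism $\phi^*\calH_{i+1}\to\calH_i$ on $X_i$. Let
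\[
\calT=\{(x_0,\dots,x_{f-1}) : x_{i+1}\equiv\phi(x_i)\bmod p^\epsilon\text{ for }0\leq i<f-1\}.
\]
This is an affinoid subdomain of $X_0\times\dots\times X_{f-1}$. On $\calT$, parallel transport from $x_{i+1}$ to $\phi(x_i)$ converges. Composing it with Frobenius and iterating, we get analytic horizontal isomorphisms $\Psi_i\colon\calH_{i,x_i}\to\calH_{0,x_0}$.

Let $Y\subseteq\Gr^f$ be the set of $f$-tuples that lie in a single fibre of $I\to\PP(E)$, for some type with $j<c$. It is closed and stable under the diagonal action of $\GL_{2g}$. By Section~\ref{sec:periods}, it has dimension at most $4g^2-1+f(c-1)$. Define
\[
\calZ=\{(x_i)_i\in\calT : (\Psi_i\Fil_{x_i})_i\in Y\}.
\]
In the formal neighbourhood of a point of $\calT$ we may use a horizontal frame of $\calH_0$. The map to $\Gr^f$ is then a product of period maps, up to linear isomorphisms, and so it is a closed immersion. Hence $\dim\calZ\leq\dim Y$.

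Let $x$ be as in the statement, and let $x^0$ be the $W$-point with the same reduction whose coordinates are Teichm\"uller lifts. Then $x\equiv x^0\bmod p^\epsilon$ and $\phi(\sigma^ix^0)=\sigma^{i+1}x^0$, so $(\sigma^ix)_i\in\calT$. Parallel transport to $\sigma^ix^0$ identifies the fibre of $\calH_i$ at $\sigma^ix$ with $(\sigma^i)^*\DD\otimes\C_p$. Under this identification the Hodge filtration lies on $(\sigma^i)^*\check Z(M,j)$, and $\Psi_i$ is the linearization of $\Phi^i$. Since $\check Z(M,j)$ is stable under $\Phi$, it contains all the planes $\Psi_i\Fil_{\sigma^ix}$. Thus $(\sigma^ix)_i\in\calZ$.
\end{proof}

\begin{lemma}\label{lem:null}
Let $\calZ$ be an affinoid space over $\C_p$ of dimension less than $N$, and let $\psi\colon\calZ\to\C_p^N$ be analytic. Let $\Lambda$ be the $\Z_p$-span of a basis of $\C_p^N$. Then $\psi(\calZ)\cap\Lambda$ has Haar measure zero in $\Lambda$.
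\end{lemma}

\begin{proof}
We may assume that $\Lambda=\Z_p^N$. By Noetherian induction, $\calZ(\C_p)$ is a finite union of analytic manifolds of dimension less than $N$ on which $\psi$ has constant rank. They are second countable, because $\C_p$ is separable. By the constant rank theorem in characteristic zero \cite[Part~II, Chapter~III]{SerreLie}, $\psi(\calZ)$ is covered by countably many sets, each of which is the zero set of a nonzero power series on a ball. Such a zero set meets $\Z_p^N$ in a null set, by the theorems of Strassmann and Fubini.
\end{proof}

\subsection{End of the proof}
Let $p$ be large, and let $f\geq4g^2$ be the residue degree of $\frp$. The embedding $\Qbar\to\C_p$ maps $R$ into $W$ and identifies $\calO_{F_\frp}$ with $W(\F_{p^f})$. For each chart take $\calZ$ from Lemma~\ref{lem:affinoid}. Then $\dim\calZ<fc$. For $t=(h_1,\dots,h_c)\in T(\calO_{F_\frp})$ define
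\[
\psi_t\colon\calZ\longrightarrow\C_p^{fc},\qquad (x_i)_i\longmapsto\bigl((\sigma^ih_l)(x_i)\bigr)_{i,l},
\]
and let $B_\calX$ be the set of $t$ for which $\psi_t$ has a zero. If $\Delta(t)$ is a unit and $V'_t$ has a constrained point, then $t\in B_\calX$ for some chart, by Proposition~\ref{prop:unramified} and Lemma~\ref{lem:affinoid}.

The set $B_\calX$ is closed. Indeed, $t\notin B_\calX$ if and only if the entries of $\psi_t$ generate the unit ideal of the Banach algebra $\calO(\calZ)$, and this is an open condition.

To see that $B_\calX$ is null, fix $t$ and consider the tuples $(h_l-a_l\omega^d)_l$ with $a\in\calO_{F_\frp}^c$. Such a tuple lies in $B_\calX$ exactly when $(\sigma^ia_l)_{i,l}\in\psi_t(\calZ)$. The map $a\mapsto(\sigma^ia_l)_{i,l}$ identifies $\calO_{F_\frp}^c$ with the $\Z_p$-span of a basis of $\C_p^{fc}$. By Lemma~\ref{lem:null} these $a$ form a null set, and by Fubini's theorem so does $B_\calX$. There are finitely many charts, so Theorem~\ref{thm:criterion} follows. \qed

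\section{Special subvarieties}\label{sec:special}
To apply Theorem~\ref{thm:criterion} we need to know that unlikely points are constrained. This is standard $p$-adic Hodge theory.

\begin{lemma}\label{lem:hodge}
Let $A$ be an abelian variety over a number field in $\Qbar\subset\C$, with good reduction at the place given by an embedding $\Qbar\to\C_p$. Let $G\subseteq\GL(H^1(A_{\Qbar},\Q_p))$ be a connected reductive group that contains the image of an open subgroup of the Galois group.
\begin{enumerate}
\item The abelian variety $A$ is $j$-constrained, for some $j$, by a group $M$ that corresponds to $G$ under the crystalline comparison isomorphism.
\item One may take for $G$ the Mumford--Tate group of $A$, extended to $\Q_p$. Then $j$ is the dimension of the orbit of the complex Hodge filtration under the Mumford--Tate group.
\end{enumerate}
\end{lemma}

\begin{proof}
A reductive group is the stabilizer of finitely many tensors \cite[Proposition~3.1]{DeligneHodge}. The tensors defining $G$ are invariant under an open subgroup of the decomposition group. So the comparison isomorphism carries them to tensors on $\DD$ that are fixed by $\Phi$ and lie in $\Fil^0$. Let $M$ be the stabilizer of these. It is a form of $G$ and is stable under $\Phi$. The Hodge filtration is split by a cocharacter of $M$, by \cite[Lemma~1.4.5]{Kisin}. This proves (1).

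Hodge classes on $A$ are absolute Hodge \cite[Theorem~2.11]{DeligneHodge}. Hence the Mumford--Tate group contains the image of an open subgroup of the Galois group, and the de Rham components of its invariant tensors are defined over $\Qbar$. By a theorem of Blasius and Wintenberger \cite{Blasius}, the $p$-adic comparison isomorphism carries the \'etale component of a Hodge class to its de Rham component. So the pair $(M,\Fil)$ over $\C_p$ and its complex counterpart are base changes of the same pair over $\Qbar$. This proves (2).
\end{proof}

Call $t\in T(\calO_F)$ \emph{good} if, for some prime $p$ not invertible in $R$ and some embedding $\Qbar\to\C_p$, the value $\Delta(t)$ is a unit and $V_t'$ has no constrained point.

\begin{lemma}\label{lem:density}
Suppose that $d\geq d_0$ and that $F$ has infinitely many primes of residue degree at least $4g^2$. Then the good $t$ have density one in $T(\calO_F)$.
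\end{lemma}

\begin{proof}
Let $\frp$ be such a prime, of large norm $q$, and choose an embedding inducing it. The set of $t\in T(\calO_{F_\frp})$ for which $\Delta(t)$ is not a unit is closed, and its measure is at most $(\deg\Delta)/q$. By Theorem~\ref{thm:criterion}, the $t$ that are not good lie in a closed set of measure at most $(\deg\Delta)/q$.

A closed set is the intersection of its saturations modulo the powers of $\frp$, and $T(\calO_F)$ is equidistributed modulo each power of $\frp$. So the $t$ that are not good have upper density at most $(\deg\Delta)/q$. Now let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f_0=4g^2$, and take $d_0$ from Lemma~\ref{lem:position}. Let $t$ be good. By Lemma~\ref{lem:position}(1), $V_t$ is smooth and projective of codimension $c$. By Lemma~\ref{lem:density}, it remains to prove that $V_t$ is typical. It suffices to do this for $V'_t\subseteq S'$.

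Let $Z\subseteq S'$ be a special subvariety of dimension $j$, with generic Mumford--Tate group $M$. At a point $x\in Z(\C)$, the period map identifies each local branch of $Z$ with an open subset of a component $\check Z$ of $\check Z(M_\C,j)$.

Suppose that $j\geq c$, and that $V_t'$ meets a branch of $Z$ at $x$ in dimension greater than $j-c$. Cut $\check Z$ by $j-c$ general hyperplanes through $\per_x(x)$. Some component $Y$ of the result has dimension $c$ and degree at most $D$, and $\per_x^{-1}(Y)$ meets $V_t'$ in positive dimension at $x$. This contradicts Lemma~\ref{lem:position}(2).

Suppose that $j<c$ and $V'_t\cap Z\neq\emptyset$. Both varieties are defined over $\Qbar$, so they have a common point $x\in S'(\Qbar)$. Take an embedding $\Qbar\to\C_p$ for which $t$ is good. Then $x$ is integral, so $A_x$ has good reduction. The orbit of its Hodge filtration under its Mumford--Tate group lies in $\check Z$, and hence has dimension less than $c$. By Lemma~\ref{lem:hodge}(2) the point $x$ is constrained, a contradiction.
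\end{proof}

\section{Galois images}\label{sec:galois}
In this section $S'=S=\calA_{g,N}$ and $n=g(g+1)/2$. The Satake boundary has dimension $n-g$. The hypothesis of Theorem~\ref{thm:Ag} gives $c\geq n-g+2$, so \eqref{eq:c} holds.

\begin{lemma}\label{lem:index}
Let $g\geq3$, and let $M\subseteq\GSp_{2g}$ be a connected reductive group over an algebraically closed field of characteristic zero. Let $L$ be the weight one space of a balanced cocharacter $\mu$ of $M$. If $M$ does not contain $\Sp_{2g}$, then the $M$-orbit of $L$ has dimension at most $n-g+1$.
\end{lemma}

\begin{proof}
We may work over $\C$. The plane $L$ is Lagrangian. The dimension of its orbit equals that of each of the two nonzero weight spaces of $\mu$ on $\operatorname{Lie}M$. The corresponding weight spaces of $\mathfrak{sp}_{2g}$ have dimension $n$ and generate $\mathfrak{sp}_{2g}$. So the orbit is a proper subvariety of the Lagrangian Grassmannian.

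Choose a maximal compact subgroup $K_M$ of $M$ containing $\mu(U(1))$, and a maximal compact subgroup $K$ of $\GSp_{2g}(\C)$ containing $K_M$. The Lagrangian Grassmannian is a symmetric space under $K$, and the symmetry at $L$ is $\mu(-1)\in K_M$. Hence the orbit $M\cdot L=K_M\cdot L$ is totally geodesic. By Berndt and Olmos \cite{BerndtOlmos}, a proper totally geodesic submanifold of this symmetric space, or equivalently of its noncompact dual, has real codimension at least $2g-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ag}]
By Lemma~\ref{lem:density} we may assume that $t$ is good, and we fix an embedding $\Qbar\to\C_p$ that shows this. The geometric assertions about $V_t$ follow from Lemma~\ref{lem:position}(1).

Let $x\in V_t(\Qbar)$, and let $G\subseteq\GSp_{2g}$ be the identity component of the Zariski closure of the $p$-adic Galois image of $A_x$. It is reductive by Faltings \cite{Faltings}. If $G$ did not contain $\Sp_{2g}$, then by Lemmas~\ref{lem:hodge}(1) and~\ref{lem:index} the abelian variety $A_x$ would be $j$-constrained with $j\leq n-g+1<c$. This is excluded. The similitude character is cyclotomic and so has infinite image. Therefore $G=\GSp_{2g}$.

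The Mumford--Tate group of $A_x$ contains $G$ after extension to $\Q_p$, so it is $\GSp_{2g}$ as well. Thus the Mumford--Tate conjecture holds for $A_x$ at $p$. It then holds at every prime $\ell$, by Larsen and Pink \cite[Theorem~4.3]{LP}. The $\ell$-adic image is open in its Zariski closure, by Bogomolov \cite{Bogomolov}. This proves (2).

We have shown that no algebraic point of $V_t$ lies on a proper special subvariety. Since $V_t$ and the special subvarieties are defined over $\Qbar$, no complex point does. This proves (1).
\end{proof}

\end{document}
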